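\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\DIII}{D\mathrm{III}}
\newcommand{\AIII}{A\mathrm{III}}
\newcommand{\CI}{C\mathrm{I}}
\DeclareMathOperator{\Ad}{Ad}
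\DeclareMathOperator{\tr}{tr}

\title[From $\Z$ to $\Z_{16}$]{From $\Z$ to $\Z_{16}$: three-dimensional topological\\ superconductors with interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gapped free-fermion ground states with time-reversal symmetry in three dimensions carry an integer winding number. Kitaev and others predicted that interactions preserve exactly its residue modulo $16$. We prove this for lattice systems with interactions of any strength, together with the reductions to $\Z_8$ in class $\AIII$ and to $\Z_4$ in class $\CI$. The proof has two parts. (i) A Bott map whose pole is controlled by qubits disentangles sixteen copies of the basic superconductor, and turns eight copies into a bosonic topological paramagnet. (ii) That paramagnet cannot be disentangled, because a disentangler would produce an invertible planar state with a Kramers degeneracy which reflection positivity forbids. No field-theoretic description is assumed.
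\end{abstract}
\maketitle

\section{Introduction}

We begin with the mathematical question and explain its physical origin afterwards. Let $V$ be a Euclidean vector space with an orthogonal complex structure $J$. Consider a translation-invariant operator $Q$ on the real Hilbert space $\ell^2(\Z^3,V)$, with rapidly decaying kernel, such that
\begin{equation}\label{eq:Q}
 Q^{\mathrm t}=-Q,\qquad Q^2=-1,\qquad QJ=-JQ .
\end{equation}
In an eigenbasis of $J$, the Fourier transform $Q(k)$ is off-diagonal with a unitary block $q(k)$. Its winding number is
\begin{equation}
 \nu(Q)=\frac{1}{24\pi^2}\int_{\mathrm T^3}\tr\,(q^{-1}dq)^3\in\Z .
\end{equation}
The operator $Q$ defines a Gaussian pure state $\omega_Q$ on the Clifford algebra of $\ell^2(\Z^3,V)$, and $J$ defines an anti-linear symmetry $T$ of that state. Now allow the state to be deformed by any local evolution that commutes with $T$, Gaussian or not. When can $\omega_Q$ be carried into $\omega_{Q'}$? We show that this is possible if and only if $\nu(Q)\equiv\nu(Q')\pmod{16}$.

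\subsection{Motivation}

The states $\omega_Q$ are the mean-field ground states of gapped superconductors with time-reversal symmetry, or class $\DIII$. The B-phase of superfluid $^3$He has $\nu=1$. Kennedy and Zirnbauer \cite{KZ} gave a homotopy-theoretic proof of the Periodic Table \cite{SRFL,Kitaev09} for such ground states. In their language the eigenspaces of $Q(k)$ form a vector bundle of class $s=1$, and $J$ is its pseudo-symmetry.

The homotopies behind the Periodic Table stay within the Gaussian states. Real fermions interact, so an entry of the table distinguishes phases of matter only to the extent that it survives non-Gaussian deformations. Fidkowski and Kitaev \cite{FK} found that in one dimension an entry $\Z$ can shrink to $\Z_8$. In three dimensions the table has three entries $\Z$, in the classes $\DIII$, $\AIII$ and $\CI$. We determine what becomes of each.

\subsection{Relation to previous work}

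The answers $\Z_{16}$, $\Z_8$ and $\Z_4$ were predicted from the physics of surface states \cite{FCV,WS,MFCV} and from sigma models for a fluctuating Dirac mass \cite{Kitaev15,YX,MFM}. This literature also identifies $\nu=8$ with the bosonic topological paramagnet of \cite{CGLW,VS}. The number $16$ was explained by $\mathrm{Pin}^+$ bordism in \cite{KTTW,Witten}, and Freed and Hopkins \cite{FH} classified the corresponding invertible field theories. That such theories classify lattice systems remains an ansatz; see \cite{DKS} for a recent account.

For interacting lattice fermions, rigorous indices are known in one dimension \cite{BO} and in two \cite{Ogata,BBR,Sop1}. Kitaev's spectrum of invertible phases has been constructed in \cite{Kubota,JST}, but its homotopy groups are known too incompletely to settle our question. In particular, the group of invertible phases in two dimensions is unknown, and an unknown phase of that kind might serve as a symmetric surface for $\nu=8$. To our knowledge, neither the triviality of $\nu=16$ nor the non-triviality of $\nu=8$ had been proved for lattice systems.

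We use several ideas of other authors. Section \ref{sec:collapse} is an exact lattice version of the fluctuating-mass argument, built from the geodesics of the diagonal map of \cite{KZ}. Sopenko \cite{Sop2} introduced canonical purification as a way to give a bosonic invertible planar state reflection and rotation symmetries. The exchange phase in Section \ref{sec:exchange} is that of Kitaev's sixteen-fold way \cite{Kitaev06}, which was made an index of invertible states in \cite{Sop1}. Factorization along cones is taken from \cite{NO,Sop1}, and the reduction of a symmetry-protected phase to a fixed locus follows the physical picture of \cite{SHFH}. The main new ingredient is Theorem \ref{thm:real}. It holds for all invertible planar states, and so does not require their classification.

\subsection{Results}

First, we construct a symmetric local evolution that takes sixteen copies of the state with $\nu=1$ to a product state. The construction works in every dimension and does not need translation invariance (Theorem \ref{thm:collapse}). Applied to eight copies, it yields an explicit state $\eta$ of qubits (Theorem \ref{thm:eight}).

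Second, we prove that $\eta$ is in a non-trivial phase, even if arbitrary bosonic and fermionic degrees of freedom may be added (Theorem \ref{thm:eta}). This includes the non-triviality of the three-dimensional topological paramagnet among quantum spin systems.

Together these give the main result, Theorem \ref{thm:main}. In each of the three classes, $\nu$ modulo $16$ is a complete invariant for the interacting phase of a translation-invariant free-fermion ground state.

\begin{center}
\begin{tabular}{c|c|c|c}
class & symmetries & values of $\nu$ & with interactions\\ \hline
$\DIII$ & $T$ & $\Z$ & $\Z_{16}$\\
$\AIII$ & $T,\ \mathrm U_1$ & $2\Z$ & $\Z_8$\\
$\CI$ & $T,\ \mathrm{SU}_2$ & $4\Z$ & $\Z_4$
\end{tabular}
\end{center}

We make no claim about phases that contain no free-fermion state, and we do not treat the $\Z_2$ entries of the table.

\subsection{Plan of paper}

Section \ref{sec:setting} defines phases and introduces the two model states. Section \ref{sec:collapse} constructs the disentangling evolution. Section \ref{sec:rings} develops invertible states on rings and their doubles, and Section \ref{sec:real} proves the absence of Kramers degeneracy for them. Section \ref{sec:eta} applies this to $\eta$, and Section \ref{sec:main} assembles the classification. A free-fermion index calculation is left to the Appendix.

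\section{From ground states to phases}\label{sec:setting}

\subsection{Algebras and states}

By an \emph{algebra} we mean a countable graded $C^*$-tensor product of algebras $\mathrm{End}(H)$, where each $H$ is a finite-dimensional $\Z_2$-graded Hilbert space. Tensor products are graded, isomorphisms preserve the grading, and states are even. The parity automorphism is denoted by $\Gamma$, and so is the involution that implements it in a representation. We write $\omega\alpha$ for the state $\omega\circ\alpha$ if $\alpha$ is linear, and for its complex conjugate if $\alpha$ is anti-linear.

Every state in this paper is the restriction of a pure state to a tensor factor. An even central element of the von Neumann algebra of that factor commutes with the other factor too, so it is a scalar. All even normal states of this von Neumann algebra therefore have central support $1$ and are quasi-equivalent. It follows that quasi-equivalence, written $\sim$, is preserved by restriction to a tensor factor and by tensor products. For pure states it is unitary equivalence.

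\begin{lemma}\label{lem:factor}
Let $\omega$ be pure on $\A\otimes\B$, and let $\omega|_\A\sim\varphi$ with $\varphi$ pure. Then $\omega\sim\varphi\otimes\psi$ with $\psi$ pure.
\end{lemma}

\begin{proof}
In the representation of $\omega$, the support $e$ of $\varphi$ is an even minimal projection of $\A''$. It commutes with $\B$, and $e\,ab\,e=\varphi(a)\,be$ for $a\in\A$, $b\in\B$. So $\B$ acts irreducibly on the range of $e$, and any homogeneous unit vector in that range gives a state $\varphi\otimes\psi$ as required.
\end{proof}

Let $\Theta$ be an anti-linear automorphism with $\Theta^2=\Id$. We call a pure state \emph{real} if it is equivalent to a $\Theta$-invariant pure state. This holds if and only if $\Theta$ is implemented in its representation by an anti-unitary operator that commutes with $\Gamma$ and has square $+1$. The implementer is unique up to a phase, which does not affect its square.

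\begin{lemma}\label{lem:real}
Let $\Theta$ preserve both factors of $\A\otimes\B$. If $\varphi$ is real, then $\varphi\otimes\psi$ is real if and only if $\psi$ is.
\end{lemma}

\begin{proof}
One direction is clear. For the other, take $\varphi$ invariant and suppose that $\varphi\otimes\psi$ is real. The implementer of $\Theta$ commutes with $\Gamma$ and with the projection $e$ above. Hence it fixes a homogeneous unit vector in the range of $e$. This vector gives an invariant pure state on $\B$ that is equivalent to $\psi$.
\end{proof}

\subsection{Interacting phases}

Let $G$ be $\{\pm1\}$, $\mathrm U_1$ or $\mathrm{SU}_2$. A \emph{system} is an algebra with one finite-dimensional factor at each site of $\Z^d$. It carries an on-site action of $G$ in which $-1$ acts as $\Gamma$, and an on-site anti-linear automorphism $T$ that commutes with $G$ and satisfies
\begin{equation}\label{eq:T2}
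 T^2=\Gamma .
\end{equation}
The three choices of $G$ give the classes $\DIII$, $\AIII$ and $\CI$. (For $G=\mathrm U_1$, the product of $T$ with $\ii\in\mathrm U_1$ is the particle-hole conjugation of \cite{KZ}.)

A \emph{generator} is a formal sum $H(t)=\sum_x H_x(t)$ of even anti-Hermitian terms that are uniformly bounded and piecewise continuous in $t\in[0,1]$. We require that $H_x(t)$ be within $O(r^{-\infty})$ of an operator supported in the ball of radius $r$ about $x$, uniformly in $x$ and $t$. The equation
\[
 \tfrac{d}{dt}\alpha_t(a)=\alpha_t([H(t),a]),\qquad \alpha_0=\Id,
\]
defines a \emph{local evolution} $\alpha=\alpha_1$. It is \emph{symmetric} if all $H_x(t)$ are fixed by $G$ and $T$. A \emph{trivial state} is a product of invariant pure states of the sites.

\begin{definition}
Two invariant pure states are in the same phase, $\omega\simeq\omega'$, if after tensoring each with a trivial state they are related by an equivariant on-site isomorphism and a symmetric local evolution.
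\end{definition}

This is the customary definition. Under the usual regularity hypotheses, a symmetric path of gapped Hamiltonians transports its ground state by such an evolution \cite{BMNS,NSY,Ogata}. Conversely, applying such an evolution to a gapped Hamiltonian gives a gapped path. Phases form a commutative monoid under $\otimes$.

A generator is \emph{concentrated near} $S\subset\R^d$ if all bounds on $H_x$ hold with an extra factor $O(\mathrm{dist}(x,S)^{-\infty})$. We use two standard consequences of Lieb--Robinson bounds \cite{NSY,KS}.
\begin{itemize}
\item[(L1)] Local evolutions form a group. Those with a generator concentrated near $S$ form a normal subgroup. Two evolutions agree modulo this subgroup if the difference of their generators is concentrated near $S$.
\item[(L2)] An evolution concentrated near a point is conjugation by an even unitary of the algebra.
\end{itemize}
To \emph{truncate} an evolution to a region $W$, we keep the terms with $x\in W$ and apply to them the tracial conditional expectation onto the algebra of $W$. Truncation preserves symmetry.

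\subsection{Free fermions}\label{sec:free}

Let $G$ act orthogonally on $V$, commuting with $J$, with $-1$ acting as $-1$. The fermion algebra has Hermitian generators $\gamma(v)$, real-linear in $v\in\ell^2(\Z^d,V)$, with $\gamma(v)^2=\|v\|^2$. Time reversal is $T\gamma(v)=\gamma(Jv)$. Let $Q$ satisfy \eqref{eq:Q}, commute with $G$, and have a kernel that decays uniformly faster than any power. Then $\omega_Q$ is the Gaussian state with
\[
 \omega_Q(\gamma(v)\gamma(w))=\langle v,w\rangle+\ii\langle v,Qw\rangle .
\]
An anti-linear automorphism induced by an orthogonal operator preserves $\omega_Q$ exactly when that operator anti-commutes with $Q$. We write $Q_*$ for an operator of the same kind as $Q$ that acts on $V$ alone. Its state is trivial.

\begin{example}\label{ex:He}
On $V_0=\R^2\otimes\R^2$ take the five anti-commuting real matrices
\[
 \Sigma_1=\sigma_1\otimes\sigma_1,\quad \Sigma_2=\sigma_3\otimes\sigma_1,\quad \Sigma_3=1\otimes\sigma_3,\quad Q_*=1\otimes\ii\sigma_2,\quad J=\ii\sigma_2\otimes\sigma_1 .
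\]
Let $m(k)\in\mathrm S^3$ be the unit vector along $(2-\sum_j\cos k_j,\ \sin k_1,\ \sin k_2,\ \sin k_3)$, and put
\[
 Q_0(k)=m_0(k)Q_*+\ii\sum_{j=1}^3 m_j(k)\Sigma_j .
\]
The map $m$ has degree $\pm1$. We orient the torus so that $\nu(Q_0)=1$. This is the lattice model of $^3$He-B.
\end{example}

\subsection{The topological paramagnet}\label{sec:qubits}

Take the barycentric subdivision of the cubical lattice with vertex set $2\Z^d$. Its vertex set is $\Z^d$. Color each vertex by its number of odd coordinates, so that every $d$-simplex has one vertex of each color $0,\dots,d$. Fix an integer $L\ge1$. For each vertex $v$, put a qubit at the site $Lv$, with even Pauli operators $X_v$ and $Z_v=(-1)^{s_v}$. The group $G$ acts trivially on qubits, and
\[
 T(X_v)=X_v,\qquad T(Z_v)=-Z_v .
\]
Let $\lambda_X$ be the trivial state in which all $X_v=1$.

A locally finite sum $f$ of monomials in the $s_v$, with coefficients in $\Z_2$, defines an automorphism $\kappa_f=\Ad(-1)^f$. Constant terms play no role. If $Y$ is a union of $k$-dimensional cubes of the cubical lattice, let $\Phi_Y$ be the sum of $\prod_{v\in\Delta}s_v$ over the $k$-simplices $\Delta\subset Y$. Then
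\begin{equation}\label{eq:flip}
 \Phi_Y(1+s)=\Phi_Y(s)+\Phi_{\partial Y}(s).
\end{equation}
To see this, expand the products. A face that lacks a color less than $k$ lies in an even number of simplices of each cube. A face that lacks only the color $k$ lies in one simplex of each adjacent cube.

For $d=3$ we define
\[
 \eta=\lambda_X\,\kappa_{\Phi_{\R^3}} .
\]
By \eqref{eq:flip} this state is $T$-invariant. It is a form of the group-cohomology state of \cite{CGLW}.

\section{The Bott map with a fluctuating pole}\label{sec:collapse}

Let $Q$ and $Q_*$ be as in Section \ref{sec:free}, in any dimension $d$. Throughout this section we assume:
\begin{itemize}
\item[(E)] There are anti-commuting symmetric involutions $E_0,\dots,E_{d+1}$ of $V$ that commute with $Q$, $Q_*$, $J$ and $G$.
\end{itemize}

\subsection{Textures}

For a configuration $s$ of the qubits, take the piecewise linear map $\R^d\to\R^{d+1}$ that sends a vertex $v$ to $(-1)^{s_v}$ times the basis vector numbered by its color. Normalizing it gives a map $n_s:\R^d\to\mathrm S^d$ with $n_{1+s}=-n_s$. The maps $n_s$ have a common Lipschitz constant. By a \emph{texture} we mean a map $n:\R^d\to\mathrm S^d$ with at most twice that Lipschitz constant.

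Let $M_n$ act at the site $x$ as $J\sum_{a=0}^d n_a(x/L)E_a$. Then $M_n^2=-1$, $M_n$ anti-commutes with $Q_*$, and $\|QM_n+M_nQ\|=O(1/L)$. Put
\begin{equation}\label{eq:path}
 F_n(t)=\sin(\pi t)M_n+|\cos(\pi t)|\cdot\begin{cases}Q,& 0\le t\le\frac12,\\ Q_*,&\frac12\le t\le1.\end{cases}
\end{equation}
For constant $n$ this path follows a Bott geodesic from $Q$ to the pole $M_n$, and a second one from the pole to $Q_*$. In general $F_n^2=-1+O(1/L)$. For large $L$ we may therefore define
\[
 Q_n=F_n(-F_n^2)^{-1/2},\qquad K_n=\tfrac12\dot Q_nQ_n,\qquad H_n=\tfrac14\sum_{a,b}(K_n)_{ab}\,\gamma_a\gamma_b ,
\]
where $a$ and $b$ run over an orthonormal basis of vectors supported at single sites.

Operators with rapidly decaying kernels are closed under holomorphic functional calculus, with uniform bounds; one sees this by taking iterated commutators of the resolvent with the position operators. So $H_n$ is a generator. By the resolvent identity, changing $n(\,\cdot/L)$ at distance more than $r$ from $x$ changes the terms of $H_n$ at $x$ by $O(r^{-\infty})$.

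The evolution $\alpha_{n,t}$ of $H_n$ sends $\gamma(v)$ to $\gamma(O_n(t)v)$, where $\dot O_n=O_nK_n$. Since $\dot Q_n=[Q_n,K_n]$, we have $Q_n=O_n^{-1}QO_n$. Hence, for every texture,
\begin{equation}\label{eq:transport}
 \omega_Q\,\alpha_{n,1}=\omega_{Q_*}.
\end{equation}
The operator $J'=JE_{d+1}$ anti-commutes with $Q$, $Q_*$ and $M_n$, while $JF_nJ^{-1}=-F_{-n}$. Therefore
\begin{equation}\label{eq:twoT}
 JK_nJ^{-1}=K_{-n},\qquad J'K_nJ'^{-1}=K_n .
\end{equation}

If $n$ and $n'$ agree outside a bounded set, then $H_{n'}-H_n$ is an element of the algebra. The solution of
\begin{equation}\label{eq:u}
 \dot u=u\,\alpha_{n,t}(H_{n'}-H_n),\qquad u(0)=1,
\end{equation}
is unitary and satisfies $\alpha_{n',t}=\Ad u(t)\circ\alpha_{n,t}$. Set $\varepsilon(n,n')=\omega_Q(u(1))$.

\begin{lemma}\label{lem:sign}
The number $\varepsilon(n,n')$ is $\pm1$. It is unchanged by pointwise continuous deformations of the pair, provided $n=n'$ outside a fixed bounded set.
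\end{lemma}

\begin{proof}
By \eqref{eq:transport}, $\Ad u(1)$ preserves the pure state $\omega_Q$, so $|\varepsilon|=1$. The anti-linear automorphism induced by $J'$ preserves $\omega_Q$, and it fixes $u$ by \eqref{eq:twoT}. So $\varepsilon$ is real. The decay estimates above make $\varepsilon$ continuous under the stated deformations.
\end{proof}

\subsection{Quantum control of the texture}

We now add the qubits and regard $H_{n_s}$ as a function of the operators $Z_v$. This is a generator $H$ for the joint system, and it is no longer quadratic. It is symmetric, by \eqref{eq:twoT} and $n_{1+s}=-n_s$. Its evolution $\alpha_t$ fixes every $Z_v$, and for given $s$ it acts on the fermions as $\alpha_{n_s,t}$. Let
\[
 \omega'=(\lambda_X\otimes\omega_Q)\,\alpha_1 ,
\]
so that $\omega'\simeq\omega_Q$. By \eqref{eq:transport} the restriction of $\omega'$ to the fermions is $\omega_{Q_*}$. Hence $\omega'$ is the product of $\omega_{Q_*}$ with a pure state of the qubits.

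Write $s^v$ for $s$ with the entry at $v$ flipped, and put $\varepsilon_v(s)=\varepsilon(n_s,n_{s^v})$. We have
\[
 \tfrac{d}{dt}\,X_v\alpha_t(X_v)=X_v\alpha_t(X_v)\,\alpha_t(X_vHX_v-H).
\]
So $X_v\alpha_t(X_v)$ is the solution of \eqref{eq:u} for the pair $(n_s,n_{s^v})$, viewed as a function of $s$. In the state $\lambda_X$ we have $X_v=1$, and $s$ is uniformly distributed. Therefore
\begin{equation}\label{eq:stab}
 \omega'(X_v\varepsilon_v)=\int\varepsilon_v(s)^2\,ds=1 .
\end{equation}

\begin{theorem}\label{thm:collapse}
Under the hypothesis {\rm(E)}, the state $\omega_Q\otimes\omega_Q$ is in the trivial phase.
\end{theorem}

\begin{proof}
Apply the construction to $Q\oplus Q$. This replaces $u$ by $u\otimes u$, and $\varepsilon_v$ by $\varepsilon_v^2=1$. By \eqref{eq:stab} the qubits end in the state $\lambda_X$.
\end{proof}

\subsection{Eight copies}

Let $d=3$, $V=V_0\otimes_\R\HH^2$ and $Q=Q_0\otimes1$, so that $\omega_Q=\omega_{Q_0}^{\otimes8}$. With the quaternion units $e_0,\dots,e_3$, let
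\[
 E_a=\begin{pmatrix}0&e_a\\ \bar e_a&0\end{pmatrix}\quad(a=0,\dots,3),\qquad E_4=\begin{pmatrix}1&0\\0&-1\end{pmatrix}
\]
act on $\HH^2$ from the left, and let $G\subset\mathrm{SU}_2$ act from the right. Then (E) holds. We identify $\mathrm S^3$ with the group of unit quaternions.

\begin{proposition}\label{prop:index}
Let $g$ be a texture equal to $1$ outside a bounded set. Then $\varepsilon(1,g)=(-1)^{\deg g}$ for all sufficiently large $L$.
\end{proposition}

This is a statement about free fermions, and we prove it in the Appendix.

\begin{theorem}\label{thm:eight}
For large $L$ and for each of the three groups $G$, we have $\omega_{Q_0}^{\otimes8}\simeq\eta$.
\end{theorem}

\begin{proof}
Let $n=n_s$ and $n'=n_{s^v}$. Deform $h$ from $1$ to $n(0)$ through constants, and then to $n$ through the maps $x\mapsto n(rx)$, $0\le r\le1$. The pairs $(nh^{-1},n'h^{-1})$ show that $\varepsilon(n,n')=\varepsilon(1,g)$ with $g=n'n^{-1}$. Up to translation only finitely many $g$ occur, so one value of $L$ serves for all of them in Proposition \ref{prop:index}.

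The degree of $g$ is the relative degree of $n'$ and $n$. Each tetrahedron is mapped by $n_s$ homeomorphically onto an orthant of $\mathrm S^3$. Counting the preimages of a point of the negative orthant gives
\[
 \deg g\equiv\Phi_{\R^3}(s^v)-\Phi_{\R^3}(s)\pmod 2 .
\]
Hence $X_v\varepsilon_v=\kappa_{\Phi_{\R^3}}(X_v)$. By \eqref{eq:stab} the qubits end in the state $\eta$.
\end{proof}

\section{Invertible rings and their doubles}\label{sec:rings}

It remains to show that $\eta$ is not in the trivial phase. This section and the next prepare the argument. The symmetries $G$ and $T$ play no role in them.

\subsection{Canonical purification}\label{sec:double}

We need the graded form of Woronowicz's purification \cite{Wor}. Let $\bar\A$ be the complex conjugate of an algebra $\A$. Let $\iota$ be the anti-linear involution of $\A\otimes\bar\A$ that exchanges $a$ and $\bar a$.

Given a state $\varphi$ on $\A$, put its von Neumann algebra $\M$ in standard form \cite{Haagerup}. Let $\cJ$ be the modular conjugation, and let $\Omega$ be the vector of $\varphi$ in the positive cone. Every automorphism of $\M$ has a canonical unitary implementer. It preserves the cone, commutes with $\cJ$, and depends multiplicatively on the automorphism. For $\Ad w$ it is $w\cJ w\cJ$. We implement $\Gamma$ in this way and set
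\[
 \Xi=\frac{1+\ii\Gamma}{1+\ii},\qquad I=\Xi\cJ .
\]
Then $I^2=1$, and $I\M I$ graded-commutes with $\M$. Representing $\bar b$ by $IbI$ gives a representation of $\A\otimes\bar\A$. The \emph{double} $D(\varphi)$ is the vector state of $\Omega$:
\begin{equation}\label{eq:D}
 D(\varphi)(a\bar b)=(-\ii)^{|b|}\,s_\varphi(a,b),\qquad s_\varphi(a,b)=\langle\Omega,a\cJ b\Omega\rangle .
\end{equation}
Here $|b|\in\{0,1\}$ is the parity of $b$.

\begin{lemma}\label{lem:D}
\leavevmode
\begin{enumerate}
\item[(a)] $D(\varphi)$ is pure and $\iota$-invariant, with restrictions $\varphi$ and $\bar\varphi$. If $\varphi\sim\psi$, then $D(\varphi)\sim D(\psi)$.
\item[(b)] $D(\varphi\otimes\psi)=D(\varphi)\otimes D(\psi)$. If $\varphi$ is pure, then $D(\varphi)=\varphi\otimes\bar\varphi$.
\item[(c)] As states on $\A\otimes\bar\A$, we have $D(\bar\varphi)=D(\varphi)(\Id\otimes\Gamma)$.
\item[(d)] Let $\varphi\tau=\varphi$. Then $D(\varphi)$ is invariant under $\tau\otimes\bar\tau$ if $\tau$ is linear, and under $\tau\otimes\bar\tau\Gamma$ if $\tau$ is anti-linear. If $\tau=\Ad w$ with $w\in\A$ an even unitary, then $D(\varphi)(w\bar w)=1$.
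\end{enumerate}
\end{lemma}

\begin{proof}
(a) The commutant of the representation is $\M'\cap\Xi\M\Xi^*$. Its even elements are central in $\M$, hence scalar. An odd element has the form $\Gamma m$ with $m\in\M$ odd. It commutes with $m^*$, so $mm^*+m^*m=0$ and $m=0$. Thus $D(\varphi)$ is pure. The rest follows from $I\Omega=\Omega$ and the uniqueness of the standard form.

(b) We have $s_{\varphi\otimes\psi}(a_1a_2,b_1b_2)=s_\varphi(a_1,b_1)s_\psi(a_2,b_2)$. For faithful states this follows from $s_\varphi(a,b)=\langle a^*\Omega,\Delta^{1/2}b^*\Omega\rangle$, because the modular operator $\Delta$ of a product state is a tensor product. The general case follows by approximation with faithful even normal states. The sign that arises from reordering odd elements is the factor $(-\ii)^2$ in \eqref{eq:D}. The second claim follows from (a).

(c) Use $s_{\bar\varphi}(\bar a,\bar b)=\overline{s_\varphi(a,b)}=s_\varphi(b,a)$ and $\bar ab=(-1)^{|a||b|}b\bar a$.

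(d) The number $s_\varphi(\tau a,\tau b)$ equals $s_\varphi(a,b)$ in the linear case, and its conjugate in the anti-linear case. In the latter, $\Gamma$ compensates for the conjugation of $-\ii$. The last claim holds because $w\cJ w\cJ$ fixes $\Omega$.
\end{proof}

\subsection{Rings}

A \emph{ring} is an algebra $\A=\bigotimes_i\A_i$ with finitely many cyclically ordered factors, at least three, which we call \emph{cells}. The cells may be infinite-dimensional. For a set $Y$ of cells we write $\A_Y$ for its algebra, $\omega_Y$ for the restriction of a state, and $\Gamma_Y$ for the parity of $\A_Y$.

\begin{definition}
A bond state on a ring $\B$ is given by factorizations $\B_i=\B_i^-\otimes\B_i^+$ and pure states $b_i$ on the algebras $\cC_i=\B_i^+\otimes\B_{i+1}^-$. It is the product $\bigotimes_i b_i$. A pure state $\omega$ on a ring $\A$ is invertible if there is a pure state $\omega'$ on a ring $\A'$ such that $\omega\otimes\omega'$ is equivalent to a bond state, with cells $\B_i=\A_i\otimes\A_i'$.
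\end{definition}

Invertibility is preserved by tensor products, by automorphisms of single cells, and by merging adjacent cells. Parts (a) and (c) of the next lemma have close relatives in \cite{Sop1}.

\begin{lemma}\label{lem:ring}
Let $\omega$ be invertible.
\begin{enumerate}
\item[(a)] On a union of arcs, any two of which are separated by at least one cell on each side, $\omega$ is quasi-equivalent to the product of its restrictions.
\item[(b)] If $\mu$ is pure and $\mu_{[i,i+1]}\sim\omega_{[i,i+1]}$ for all $i$, then $\mu\sim\omega$.
\item[(c)] Let $g$ be an automorphism of $\A_{[i,j]}$ with $\omega g\sim\omega$. Let $U_g$ be its implementer, of parity $|g|$. Then $\Gamma^{|g|}U_g$ lies in the von Neumann algebra of $\A_{[i-1,j+1]}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) This is clear for a bond state. Now restrict from $\B$ to $\A$.

(b) The restriction of $\mu\otimes\omega'$ to each $\cC_i$ is quasi-equivalent to $b_i$. Lemma \ref{lem:factor} gives $\mu\otimes\omega'\sim\omega\otimes\omega'$, and we restrict to $\A$.

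(c) The implementer is homogeneous because $g$ commutes with $\Gamma$. Put $u=\Gamma^{|g|}U_g$. In the representation of $\omega\otimes\omega'$, the operator $u\otimes1$ graded-commutes with every $\cC_l$ that does not meet the cells $[i,j]$. The representation is a tensor product of irreducible representations of the $\cC_l$. So $u\otimes1$ lies in the von Neumann algebra of the remaining $\cC_l$, and hence in that of $\B_{[i-1,j+1]}$. Take the partial expectation in $\omega'$.
\end{proof}

On a proper arc $[1,m]$, the bond state restricts to $l\otimes b_1\otimes\dots\otimes b_{m-1}\otimes r$, with states $l$ on $\B_1^-$ and $r$ on $\B_m^+$. Lemma \ref{lem:D} gives
\begin{equation}\label{eq:Dbond}
 D(\omega_{[1,m]})\otimes D(\omega'_{[1,m]})\sim D(l)\otimes\bigotimes_{i=1}^{m-1}(b_i\otimes\bar b_i)\otimes D(r).
\end{equation}
In particular, $D(\omega_{[1,m]})$ is invertible on the ring with cells $1,\dots,m,\bar m,\dots,\bar1$.

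\subsection{From planes to rings}

A \emph{planar algebra} is an algebra whose finite-dimensional factors have positions in $(\Z+\frac12)^2$. Infinitely many factors may share a position. Three or more rays from the origin that avoid $(\Z+\frac12)^2$ cut the plane into cones, and so make the algebra a ring. We call a pure state on a planar algebra invertible if it is invertible for every such finite partition.

\begin{lemma}\label{lem:planar}
The following operations preserve invertibility of planar states:
\begin{enumerate}
\item[(a)] tensoring with a pure product state;
\item[(b)] conjugating by a locally finite family of commuting even local unitaries, whose supports have uniformly bounded diameter;
\item[(c)] restricting to one side of a coordinate axis and doubling, with the conjugate factors placed at the mirror positions.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is clear. For (b), trisect each cone of the given partition. A bond state for the fine partition is a bond state for the given one, with each cone factorized inside its middle third. Discard finitely many unitaries, which does not change the equivalence class. Each remaining unitary lies either in the two thirds next to one of the given rays, or inside one of the given cones. Apply those of the first kind first; they only change the $b_i$. Those of the second kind give automorphisms of single cells.

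For (c), refine the partition to a mirror-symmetric one that contains the axis, and use \eqref{eq:Dbond}.
\end{proof}

\section{Absence of Kramers degeneracy}\label{sec:real}

We now consider an anti-linear symmetry that rotates a ring by half a turn. The number $24$ below only provides enough room.

\begin{theorem}\label{thm:real}
Let $\omega$ be an invertible state on a ring with cells $i\in\Z/24\Z$. Let $\Theta$ be an anti-linear automorphism with
\[
 \Theta(\A_i)=\A_{i+12},\qquad\Theta^2=\Id,\qquad\omega\Theta\sim\omega .
\]
Then $\omega$ is real.
\end{theorem}

Put $P=[1,12]$. Using $\Theta$, we identify $\A$ with $\A_P\otimes\bar\A_P$, so that $\Theta=\iota$. We shall compare $\omega$ with the real state $D(\omega_P)$. The two differ only near the ends of $P$. For bosons the difference is itself a double, and that finishes the proof. For fermions the sign in Lemma \ref{lem:D}(c) leaves a flux of fermion parity behind, and we must also show that this flux has no Kramers degeneracy.

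\subsection{Comparison with the double}\label{sec:compare}

Fix $\omega'$ and a bond state as in the definition of invertibility. Adjoin to $\A\otimes\A'$ the conjugate ring $\bar\A'$, rotated by $12$ cells, and let $\Theta$ exchange $\A'$ and $\bar\A'$. For a pure state $\mu$ on $\A$ write $\hat\mu=\mu\otimes\omega'\otimes\bar\omega'$. By Lemma \ref{lem:real}, $\hat\mu$ is real if and only if $\mu$ is.

Let $\N_j=\cC_{j-1}\otimes\cC_j\otimes\cC_{j+1}$, so that $\B_{[j,j+1]}\subset\N_j\subset\B_{[j-1,j+2]}$. Factorize
\[
 \A\otimes\A'\otimes\bar\A'=\N_0\otimes\Theta\N_0\otimes\cO .
\]
The algebra $\cO$ is $\Theta$-invariant. It is a tensor factor of $\A_Y\otimes\A'\otimes\bar\A'$, where
\[
 Y=[2,11]\cup[14,23].
\]
On $\N_0$, the state $\hat\omega$ is quasi-equivalent to $b=b_{-1}\otimes b_0\otimes b_1$. Since $\hat\omega\Theta\sim\hat\omega$, it is quasi-equivalent to $\bar b$ on $\Theta\N_0$. Lemma \ref{lem:factor} gives
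\[
 \hat\omega\sim b\otimes\bar b\otimes\zeta
\]
with $\zeta$ pure on $\cO$. By Lemma \ref{lem:real}, $\omega$ is real if and only if $\zeta$ is.

Call a pure state $\mu$ on $\A$ \emph{admissible} if $\mu_Y\sim\omega_Y$. In that case $\hat\mu|_\cO\sim\zeta$, and so
\begin{equation}\label{eq:adm}
 \hat\mu\sim\xi_\mu\otimes\zeta
\end{equation}
with $\xi_\mu$ pure on $\N_0\otimes\Theta\N_0$. The state $D(\omega_P)$ is admissible. Indeed, by \eqref{eq:Dbond} and Lemma \ref{lem:ring}(a), both it and $\omega$ are quasi-equivalent on $Y$ to $\omega_{[2,11]}\otimes\overline{\omega_{[2,11]}}$.

\begin{lemma}\label{lem:mirror}
Let $p$ be an automorphism of $\A_P$ that acts as $\Id$ on $\A_{[1,2]}$ and as $\Gamma$ on $\A_{[11,12]}$. Put $\mu=D(\omega_P)(p\otimes\Id)$. Then the restriction of $\hat\mu$ to $\N_0\otimes\Theta\N_0$ is quasi-equivalent to a real pure state.
\end{lemma}

\begin{proof}
Apply \eqref{eq:Dbond} to the arcs $P$, $[1,3]$ and $[10,12]$. It shows that
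\[
 D(\omega_P)\sim D(\omega_{[1,3]})\otimes D(\omega_{[10,12]})\qquad\text{on the cells }[-1,2]\cup[11,14].
\]
Since $\omega_{[10,12]}\sim\overline{\omega_{[-2,0]}}$, Lemma \ref{lem:D}(c) gives $D(\omega_{[10,12]})\sim D(\omega_{[-2,0]})\Gamma_{[10,12]}$. Introduce the state
\[
 \varphi=\omega_{[-2,0]}\otimes\omega_{[1,3]}\otimes\omega'\qquad\text{on}\qquad\F=\A_{[-2,3]}\otimes\A'=\N_0\otimes\F_0 .
\]
Its double is a state on $\F\otimes\Theta\F$, and we have shown that
\begin{equation}\label{eq:mirror}
 \widehat{D(\omega_P)}\sim D(\varphi)\,\Gamma_{[10,12]}\qquad\text{on }\A_{[-1,2]\cup[11,14]}\otimes\A'\otimes\bar\A' .
\end{equation}
This algebra contains $\N_0\otimes\Theta\N_0$. There the left side is quasi-equivalent to a pure state, by \eqref{eq:adm}. By Lemma \ref{lem:factor}, the pure state $D(\varphi)\Gamma_{[10,12]}$ is then equivalent to a product of states on $\N_0\otimes\Theta\N_0$ and $\F_0\otimes\Theta\F_0$. Restricting to $\F$ yields
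\[
 \varphi\sim\varphi|_{\N_0}\otimes\varphi|_{\F_0}.
\]
Hence, on $\N_0\otimes\Theta\N_0$, the untwisted double $D(\varphi)$ is quasi-equivalent to $D(\varphi|_{\N_0})$. This state is pure and real. Finally, composing \eqref{eq:mirror} with $p$ removes the factor $\Gamma_{[10,12]}$.
\end{proof}

By \eqref{eq:adm} and Lemma \ref{lem:real}, the theorem will follow once we find such a $p$ for which $\mu$ is admissible and real.

\subsection{Parity strings}

Set $(j_1,j_2,j_3,j_4)=(4,8,16,20)$, with indices modulo $4$. For an invertible ring state $\chi$, let $\bar\chi$ be its conjugate rotated by $12$ cells. Replacing $\omega$ by $\omega\otimes\chi\otimes\bar\chi$ preserves the hypotheses of the theorem and does not affect reality.

\begin{lemma}\label{lem:string}
After such a replacement, there are automorphisms $\rho_a$ of $\A_{[j_a,j_a+1]}$ with $\Theta\rho_a\Theta=\rho_{a+2}$, such that each of
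\[
 g_a=\rho_a^{-1}\,\Gamma_{[j_a,\,j_{a+1}-1]}\,\rho_{a+1}
\]
satisfies $\omega g_a\sim\omega$.
\end{lemma}

\begin{proof}
Let $j\in\{4,8\}$. We first claim that the restriction of $(\omega\Gamma_{j+1})\otimes\omega'$ to $\cC_j$ is quasi-equivalent to a pure state $b_j'$. In physical terms, a parity flux binds no Majorana mode.

Take $\mu=D(\omega_P)\Gamma_{[j+1,12]}$ and write $\cO=\N_j\otimes\cO_j$. By Lemma \ref{lem:factor}, $\hat\omega$ is quasi-equivalent to a pure state on $\cO_j$. The algebra $\cO_j$ involves the cells of $\A$ only in the three separated arcs $[2,j-1]$, $[j+2,11]$ and $[14,23]$. On their union, $D(\omega_P)$ and $\omega$ are quasi-equivalent to the same product of three even states, and $\Gamma_{[j+1,12]}$ preserves that product. So $\hat\mu\sim\hat\omega$ on $\cO_j$.

By Lemma \ref{lem:mirror}, $\hat\mu$ is also quasi-equivalent to a pure state on $\N_0\otimes\Theta\N_0$. On $\cC_{j-1}$ and $\cC_{j+1}$ it coincides with $\hat\omega$, hence is quasi-equivalent to $b_{j-1}$ and $b_{j+1}$. The only factor left is $\cC_j$, and Lemma \ref{lem:factor} proves the claim.

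Since $\omega$ is even, $\omega\Gamma_j$ and $\omega\Gamma_{j+1}$ agree on $[j,j+1]$. Applying Lemma \ref{lem:factor} to every $\cC_i$, we get
\begin{equation}\label{eq:fluxstate}
 (\omega\Gamma_{[5,8]})\otimes\omega'\sim b_4'\otimes b_8'\otimes\bigotimes_{i\ne4,8}b_i .
\end{equation}

Let $\chi$ be the product of $\omega'$, a new copy of $\omega$, and two reservoirs. The reservoir for $j\in\{4,8\}$ is placed in the cell $j$. It consists of copies of $\cC_j$ numbered by $\Z\setminus\{0\}$, in the state $b_j'$ for negative numbers and $b_j$ for positive numbers. Give $\cC_j$ itself the number $0$. A shift $h_j$ along this row then changes $b_j'$ to $b_j$ on $\cC_j$ and restores the reservoir.

The state $\chi\otimes\bar\chi$ is equivalent to a bond state. Let $\Gamma^\chi$ be the total parity of its bonds numbered $4,\dots,8$; this preserves its equivalence class. By \eqref{eq:fluxstate}, the automorphism
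\[
 g_1=\Gamma^\chi\,\Gamma_{[5,8]}\,h_4\,h_8
\]
preserves the class of $\omega\otimes\chi\otimes\bar\chi$. Here $\Gamma_{[5,8]}$ acts on the original ring only. On the enlarged ring, $g_1$ is the product of an automorphism of the cells $[4,5]$, the full parity of $[6,7]$, and an automorphism of $[8,9]$. So it has the stated form, and this defines $\rho_1$ and $\rho_2$. Define $\rho_3$ and $\rho_4$ by conjugation with $\Theta$.

Then $g_3=\Theta g_1\Theta$ preserves the class too. On any two adjacent cells, $g_2$ agrees with one of $\Id$, $\Gamma$, $\Gamma g_1^{-1}$ and $\Gamma g_3^{-1}$. By Lemma \ref{lem:ring}(b) it preserves the class, and hence so does $g_4=\Theta g_2\Theta$.
\end{proof}

From now on $\omega$ denotes the enlarged state. Section \ref{sec:compare} applies to it as well.

\subsection{The exchange phase}\label{sec:exchange}

Put $k_a=\rho_a^2$. All the $g_a$ and $k_a$ commute, and $g_a^2=k_a^{-1}k_{a+1}$. Thus $\omega k_a\sim\omega k_{a+1}$. On any two adjacent cells, one of $k_a$ and $k_{a+1}$ acts trivially. Lemma \ref{lem:ring}(b) therefore gives $\omega k_a\sim\omega$.

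\begin{lemma}\label{lem:exchange}
The implementer of $k_2$ is even and commutes with the implementer of $g_2$.
\end{lemma}

\begin{proof}
On the abelian group generated by the $g_a$ and $k_a$, define
\[
 U_gU_h=(-1)^{|g||h|}\,c(g,h)\,U_hU_g .
\]
Then $c$ is a bicharacter with $c(g,h)c(h,g)=1$ and $c(g,g)=(-1)^{|g|}$. If $h$ is supported in $[i,j]$, Lemma \ref{lem:ring}(c) shows that
\[
 c(g,h)=\begin{cases}1&\text{if $g=\Id$ on $[i-1,j+1]$,}\\ (-1)^{|h|}&\text{if $g=\Gamma$ on $[i-1,j+1]$.}\end{cases}
\]
The second case applies to $g=g_1g_2g_3$ and $h=g_2$, and gives $c(g_1,g_2)=c(g_2,g_3)$. It also applies to $g=g_2g_3g_4$ and $h=g_3$, and gives $c(g_2,g_3)=c(g_3,g_4)$. Call the common value $\theta$.

The symmetry $\Theta$ is implemented by an anti-unitary operator and takes $(g_1,g_2)$ to $(g_3,g_4)$. So $\theta=\bar\theta$, that is, $\theta^2=1$. Using the first case we now obtain
\begin{align*}
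 c(g_2,k_2)&=c(g_2,k_1)\,c(g_2,g_1)^2=\theta^{-2}=1,\\
 (-1)^{|k_2|}=c(k_2,k_2)&=c(k_3,k_2)\,c(g_2,k_2)^{-2}=1 .\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:real}]
Let $p=\rho_2^{-1}\Gamma_{[8,12]}$ be the restriction of $g_2$ to $\A_P$, and put $\mu=D(\omega_P)(p\otimes\Id)$. Lemma \ref{lem:mirror} applies to this $p$. From $\omega g_2\sim\omega$ we get $\omega_{[2,11]}\,p\sim\omega_{[2,11]}$, so $\mu$ is admissible. It remains to show that $\mu$ is real.

Let $\M$ be the von Neumann algebra of $\A_P$ in the representation of $\omega$. The automorphism $p$ extends to $\M$ as $\Ad U_{g_2}$. By Lemmas \ref{lem:ring}(c) and \ref{lem:exchange}, $w=U_{k_2}^{-1}$ is an even unitary in $\M$ with
\[
 p^2=\Ad w,\qquad p(w)=w .
\]
(The second equation says that Connes' obstruction \cite{Connes} of $p$ is trivial.)

Pass to the standard form of $\M$, with $I$ as in Section \ref{sec:double}. Let $W$ be the canonical implementer of $p$. It commutes with $\Gamma$ and $I$, and $W^2=wIwI$. The representation of $\mu$ sends $a$ to $p(a)$ and $\bar b$ to $IbI$. Consider the even anti-unitary operator
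\[
 \hat\Theta=wIW^{-1}.
\]
It conjugates $p(a)$ to $IaI$, and $IbI$ to $w\,p^{-1}(b)\,w^*=p(b)$. So it implements $\Theta$. Its square is
\[
 \hat\Theta^2=w\,I\,p^{-1}(w)\,I\,W^{-2}=wIwI\,W^{-2}=1 .
\]
Thus $\mu$ is real, and hence so is $\omega$.
\end{proof}

\section{From a disentangler to a Kramers doublet}\label{sec:eta}

We return to three dimensions and take $G=\{\pm1\}$. Give the site $x\in\Z^3$ the planar position $(x_1+\frac12,x_2+\frac12)$. The algebra of a half-space $x_3\ge0$ or $x_3<0$ then becomes a planar algebra. Let $\Pi$ be the plane $x_3=0$.

\subsection{A symmetric surface}

\begin{lemma}\label{lem:surface}
If $\eta$ is in the trivial phase, then some system on the half-space $x_3\ge0$, containing the qubits of that half-space, has an invertible state $\psi$ that is invariant under $\kappa_{\Phi_\Pi}T$.
\end{lemma}

\begin{proof}
By assumption, $\eta\otimes\lambda_1=\lambda_2\alpha$ with trivial states $\lambda_1,\lambda_2$ and a symmetric local evolution $\alpha$. Hence $\lambda=\lambda_2\alpha\kappa_{\Phi_{\R^3}}$ is a product state. Let $\alpha_\pm$ be the truncations of $\alpha$ to the two half-spaces, and let $\lambda_2^\pm$ be the restrictions of $\lambda_2$. Let $\Phi_\pm$ consist of the terms of $\Phi_{\R^3}$ that are supported in the respective half-space. Define
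\[
 \psi=\lambda_2^+\alpha_+\kappa_{\Phi_+},\qquad \psi'=\lambda_2^-\alpha_-\kappa_{\Phi_-}.
\]
The state $\lambda_2^+\alpha_+$ is $T$-invariant. So $\psi$ is invariant under $\kappa_{\Phi_+}T\kappa_{\Phi_+}$, which equals $\kappa_{\Phi_\Pi}T$ by \eqref{eq:flip}.

By (L1) we have $\psi\otimes\psi'=\lambda\beta$ with $\beta$ concentrated near $\Pi$. Given a partition into cones, let $W_i\subset\Z^3$ be the sites with position in the $i$-th cone. Let $\beta_i$ be the truncation of $\beta$ to $W_i$. The terms lost in truncation decay away from $\Pi$ and also away from the walls between the $W_i$. Hence $\beta=\beta'\circ\bigotimes_i\beta_i$, with $\beta'$ concentrated near the rays in which these walls meet $\Pi$.

Split each $W_i$ into $W_i^-$ and $W_i^+$ by a further wall, and let $\beta_i'$ be the truncation of $\beta'$ to $W_i^+\cup W_{i+1}^-$. The terms lost this time decay away from the old rays and also away from the new walls. So they are concentrated near the origin. By (L1) and (L2),
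\[
 \psi\otimes\psi'\sim\lambda\circ\bigotimes_i\beta_i'\circ\bigotimes_i\beta_i .
\]
The state $\lambda\circ\bigotimes_i\beta_i'$ is a bond state, and the $\beta_i$ only change the factorizations of the cells. Thus $\psi$ is invertible.
\end{proof}

\subsection{Two reflections}

\begin{theorem}\label{thm:eta}
For every $L$, the state $\eta$ is not in the trivial phase of class $\DIII$.
\end{theorem}

\begin{proof}
Suppose that it is, and take $\psi$ from Lemma \ref{lem:surface}. Below, all axes and quadrants lie in $\Pi$.

\emph{First reflection.} Restrict $\psi$ to $x_2\ge0$, and dephase the qubits on the $x_1$-axis. That is, compose with the conditional expectation onto the operators that commute with their $Z_v$. Call the result $\varphi_1$. On such operators the triangles below the axis act trivially. So $\varphi_1$ is invariant under $\tau=\kappa_fT$, where $f$ is the sum of the triangles above the axis.

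The dephasing can be carried out by copying each $Z_v$, with a controlled-NOT gate, to a new qubit just below the axis. By Lemma \ref{lem:planar}, $D(\varphi_1)$ is therefore invertible. By Lemma \ref{lem:D} it is invariant under the exchange $\iota_1$ and under $\tau\otimes\bar\tau\Gamma$. The product of these two symmetries is $(\kappa_f\otimes\bar\kappa_f)S$, where
\[
 S=\iota_1\,(T\otimes\bar T\Gamma).
\]
The automorphism $S$ is linear and reflects positions in the $x_1$-axis. By \eqref{eq:T2},
\[
 S^2=(T\Gamma\otimes\bar T)(T\otimes\bar T\Gamma)=\Id .
\]

\emph{Second reflection.} Restrict $D(\varphi_1)$ to $x_1\ge0$, dephase the qubits on the $x_2$-axis, and call the result $\varphi_2$. As before, $\varphi_2$ is invariant under $\kappa_rS$, where $r$ is the sum of the triangles in the two right quadrants. Also as before, $\omega=D(\varphi_2)$ is invertible. Let $\iota_2$ be the new exchange, and put
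\[
 \Theta=\iota_2\,(S\otimes\bar S).
\]
This automorphism is anti-linear, has $\Theta^2=\Id$, and rotates positions by half a turn. If $l$ is the sum of the triangles in the two left quadrants, then Lemma \ref{lem:D} gives
\begin{equation}\label{eq:omegaTheta}
 \omega\Theta=\omega\kappa_{r+l}.
\end{equation}

Each of the four quadrants has its own copies of the qubits on its boundary. By the last statement of Lemma \ref{lem:D}(d), all copies at the same vertex have the same value of $s_v$ in the state $\omega$. The same holds in every state $\omega\kappa_f$. If each term of a sum $f'$ vanishes when copies agree, then $\kappa_{f'}$ preserves all these states. We may therefore identify the copies when we compute with them.

\emph{The doublet.} The automorphism $\Theta$ sends $Z_v$ to $-Z_{-v}$. So $\Theta\kappa_f\Theta=\kappa_{f^*}$, where $f^*$ arises from $f$ by the substitution $s_v\mapsto1+s_{-v}$. Let $y_\pm$ be the sums of the edges of the upper and lower halves of the $x_2$-axis. Applying \eqref{eq:flip} to the quadrants and to a half-axis gives
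\[
 r^*=l+y_++y_-,\qquad y_+^*=y_-+s_0 .
\]
Now put $\omega_1=\omega\kappa_{r+y_+}$. This state is invertible by Lemma \ref{lem:planar}. By \eqref{eq:omegaTheta},
\[
 \omega_1\Theta=\omega\,\kappa_{r+l+r^*+y_+^*}=\omega\,\kappa_{r+y_++s_0}=\omega_1\Ad Z_0 ,
\]
where $Z_0$ belongs to one of the four copies of the qubit at the origin.

Thus $\Theta\Ad Z_0$ preserves $\omega_1$. Let $U$ be its anti-unitary implementer that fixes the cyclic vector $\Omega$. Then $UZ_0$ implements $\Theta$. Since the four copies agree, $UZ_0\Omega=\Theta(Z_0)\Omega=-Z_0\Omega$. Hence
\[
 (UZ_0)^2\,\Omega=-UZ_0Z_0\Omega=-\Omega .
\]
So $\omega_1\Theta\sim\omega_1$, but $\omega_1$ is not real. For a centrally symmetric partition into $24$ cones, this contradicts Theorem \ref{thm:real}.
\end{proof}

\section{Classification for all three classes}\label{sec:main}

We recall what is needed from the free theory \cite{SRFL,Kitaev09,KZ,KG}. Consider the translation-invariant $Q$ of a given class in three dimensions, up to homotopy and addition of constant summands. They form a group under $\oplus$. This group is a direct sum over the subsets of $\{1,2,3\}$. The summand of a subset with $e$ elements is the entry of the Periodic Table in dimension $e$, with $e=0$ omitted. It is represented by operators that depend only on the corresponding momenta.

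The summands with $e=1,2$ are called weak. The non-zero ones are $\Z_2$ for $e=1,2$ in class $\DIII$, and $\Z$ for $e=1$ in class $\AIII$. The invariant $\nu$ vanishes on them. The summand with $e=3$ is $\Z$, and $\nu$ maps it isomorphically onto $\Z$, $2\Z$ and $4\Z$ in the classes $\DIII$, $\AIII$ and $\CI$. Its generator is $Q_0\otimes1$ on $V_0\otimes_\R\mathbb K$, with $\mathbb K=\R,\C,\HH$ respectively and $G$ acting on $\mathbb K$ from the right.

\begin{theorem}\label{thm:main}
Let $\omega_Q$ and $\omega_{Q'}$ be translation-invariant gapped free-fermion ground states in three dimensions, both of class $\DIII$, both of class $\AIII$, or both of class $\CI$. Then
\[
 \omega_Q\simeq\omega_{Q'}\quad\Longleftrightarrow\quad\nu(Q)\equiv\nu(Q')\pmod{16}.
\]
The interacting phases of these states form the groups $\Z_{16}$, $\Z_8$ and $\Z_4$ respectively.
\end{theorem}

\begin{proof}
A homotopy $Q(t)$ may be taken smooth in $t$ and $k$. Then $\frac12\dot QQ$ generates a symmetric local evolution that transports the state. So $Q\mapsto\omega_Q$ induces a homomorphism from the group above to the monoid of phases. We compute its kernel.

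A representative of a weak summand is a stack of identical decoupled layers. Four copies of one layer are in the trivial phase of two-dimensional systems. In class $\DIII$ this already holds for free fermions. In class $\AIII$ the layer is an array of decoupled chains. Two copies of a chain satisfy (E) for $d=1$, with the Pauli matrices acting on the second factor of $V\otimes_\C\C^2$, and with the value of $Q$ at $k=0$ as $Q_*$. Theorem \ref{thm:collapse} then disentangles four copies.

By symmetric rotations between the layers and added trivial layers, we can move the layers, in consecutive groups of four, onto common planes. We then disentangle within each plane. Hence all weak summands lie in the kernel.

In each class, the element of the remaining summand with $\nu=8$ is $Q_0\otimes1$ on $V_0\otimes_\R\HH^2$. Twice this element lies in the kernel, by Theorem \ref{thm:collapse}. The element itself has the phase of $\eta$, by Theorem \ref{thm:eight}. This phase is non-trivial by Theorem \ref{thm:eta}, because a disentangler in class $\AIII$ or $\CI$ is also one in class $\DIII$. The only subgroup of $\Z$ that contains $16$ but not $8$ is $16\Z$.
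\end{proof}

\begin{remark}
Theorem \ref{thm:collapse} also bounds the orders in higher dimensions, by the dimensions of Clifford modules \cite{ABS}. In class $\DIII$, the trivial phase contains $2^{4m+4}$ copies of any translation-invariant free state for $d=8m+3$, and $2^{4m+5}$ copies for $d=8m+7$. In class $\AIII$ it contains $2^{m+2}$ copies for $d=2m+1$. These are the orders predicted in \cite{MFM,QKS}. We have not proved that they are sharp for $d\ge5$, since Section \ref{sec:rings} uses that the surface is two-dimensional.
\end{remark}

\section{Appendix: proof of Proposition \ref{prop:index}}

Right multiplication by a unit imaginary quaternion makes $V=V_0\otimes_\R\HH^2$ into $\C^{16}$. All one-particle operators of Section \ref{sec:collapse} are complex-linear for this structure, and traces and determinants below are complex ones. Indices $\pm$ refer to the eigenspaces of $J'$ with eigenvalues $\pm\ii$.

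We first express $\varepsilon(1,g)$ by a winding number. The operator $K_g-K_1$ is of trace class, so $R=O_gO_1^{-1}$ differs from $1$ by a trace-class operator. By \eqref{eq:twoT}, $R=R_+\oplus R_-$. Put
\[
 \ell_\pm=\int_0^1\tr\,(R_\pm^{-1}\dot R_\pm)\,dt .
\]
Let $\Lambda$ denote second quantization. For $K$ complex-linear and of trace class, the element $\frac14\sum K_{ab}\gamma_a\gamma_b$ equals $d\Lambda(K)-\frac12\tr K$, since both have the same commutators and zero normalized trace. The solution of \eqref{eq:u} therefore satisfies
\[
 u(1)=\Lambda(R(1))\,\mathrm e^{-(\ell_++\ell_-)/2}.
\]
The operator $R(1)$ commutes with $Q$ and $J'$, which generate a copy of $\mathrm{End}(\C^2)$. So it has the same determinant $\mathrm e^{\ell_+}$ on each eigenspace of $Q$ or of $J'$. This determinant is $\omega_Q(\Lambda(R(1)))$. Hence
\[
 \varepsilon(1,g)=\mathrm e^{(\ell_+-\ell_-)/2}=(-1)^N ,
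\]
where $N$ is the winding number of the loop $\det R_+(t)/\det R_-(t)$.

Let $q_n$ and $f_n$ be the blocks of $Q_n$ and $F_n$ from the $+$ space to the $-$ space. From $Q_n=O_n^{-1}QO_n$ we get $\det R_+/\det R_-=\det(q_gq_1^{-1})$. The homotopy $F_n(-F_n^2)^{-r/2}$, $0\le r\le1$, is constant at $t=0$ and $t=1$. So $N$ is also the winding number of the determinant of
\begin{equation}\label{eq:loop}
 f_gf_1^{-1}=1+a(t,x/L)\,h(t,k).
\end{equation}
Here $a=f_g-f_1$ is a compactly supported multiplication operator that vanishes at $t=0,1$, and $h=f_1^{-1}$ is translation-invariant.

We now use the index theorem in its semiclassical form \cite{Higson}. As $L\to\infty$, the maps $a\otimes h\mapsto a(x/L)h(k)$ define an asymptotic morphism from $C_0(\R^3\times\mathrm T^3)$ to the compact operators. Since $\R^3\times\mathrm T^3$ is the cotangent bundle of the torus, the induced map on $K$-theory is the analytic index. On a torus this is, up to sign, the integral of the Chern character. Applied with the extra parameter $t\in(0,1)$, it says that for large $L$ the integer $\pm N$ is the seven-dimensional winding number of the symbol of \eqref{eq:loop}, as a function of $(t,x,k)$.

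The eight matrices $Q_*,\ii\Sigma_1,\ii\Sigma_2,\ii\Sigma_3,JE_0,\dots,JE_3$ make $\C^{16}$ an irreducible Clifford module, graded by $J'$. The off-diagonal block of Clifford multiplication is a map $\mathrm S^7\to\mathrm U_8$ of winding number $\pm1$ \cite{ABS}. The symbol of $f_n$ is this map composed with
\[
 (t,x,k)\longmapsto\big(|\cos\pi t|\,m,\ \sin(\pi t)\,n(x)\big)\in\mathrm S^7 ,
\]
where $m=m(k)$ for $t\le\frac12$ and $m=(1,0,0,0)$ for $t\ge\frac12$.

The winding integral of $f_gf_1^{-1}$ is the difference of those of $f_g$ and $f_1$. There is no boundary term, because at $t=0,1$ and for large $x$ both symbols depend only on the four variables $(t,k)$. The symbol of $f_1$ contributes nothing, and neither does that of $f_g$ for $t\ge\frac12$, as their images have dimension at most four. For $t\le\frac12$ the map for $f_g$ is the join of $m$ and $g$, whose degree is $\pm\deg m\cdot\deg g$. Thus $N=\pm\deg g$, which proves the proposition. \qed

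\end{document}
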